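\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Teo}{Theorem}
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lemma}[Teo]{Lemma}
\newtheorem{Corollary}[Teo]{Corollary}
\newtheorem{Rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Keller-Segel model after blow-up]{Large time asymptotics after blow-up for the Keller-Segel model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of the two-dimensional parabolic-elliptic Keller-Segel system when the mass $M$ is larger than $8\pi$ and solutions are continued as measures after blow-up. For any initial measure, every generalized solution eventually consists of a single Dirac mass and an integrable halo, and the Dirac mass absorbs the halo as $t\to\infty$. If the initial moment of order $M/2\pi$ is finite, the halo is asymptotic in $L^1$ to a Gaussian whose mass decays like $t^{-M/4\pi}$, and we find the optimal rate of convergence under a slightly stronger moment condition. If that moment is infinite, we give an exact equivalent of the mass of the halo in terms of the initial datum. No symmetry, regularity or uniqueness is assumed. The proof is based on a monotonicity formula for Gaussian averages of the solution and on a linearization in the frame of the Dirac mass.
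\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Keller-Segel system
\begin{equation}\label{KS}
\left\{\begin{array}{ll}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\,\nabla v)&\quad x\in\R^2,\ t>0\,,\\[4pt]
v=-\frac1{2\pi}\log|\cdot|*\rho&\quad x\in\R^2,\ t>0\,,\\[4pt]
\rho(0)=\rho_0\,,&
\end{array}\right.
\end{equation}
where $\rho_0$ is a nonnegative measure with finite mass $M$. The large time behavior is well understood for $M\le8\pi$. If $M<8\pi$, solutions spread and converge to a stationary profile in self-similar variables \cite{BDP}. J.F.~Campos and J.~Dolbeault \cite{CD} identified the optimal rate by showing that the linearized operator has a spectral gap equal to $1$ for all subcritical masses; see \cite{EM} for a larger class of data. If $M=8\pi$ and the second moment is finite, solutions concentrate in infinite time \cite{BCM}, at a universal logarithmic rate \cite{BC1}. If $M>8\pi$, classical solutions blow up in finite time \cite{JL,Wei}, and the recent classification of radial solutions \cite{BC2} stops at the first singularity. Our purpose is to describe the limit $t\to\infty$ in this last range.

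Blow-up is the formation of a point aggregate, and the evolution goes on afterwards. We use the notion of solution of F.~Poupaud \cite{P} and of J.~Dolbeault and C.~Schmeiser \cite{DS}. For a test function $\phi$, let
\[
H_\phi(x,y):=\frac{(\nabla\phi(x)-\nabla\phi(y))\cdot(x-y)}{|x-y|^2}\quad\mbox{if }x\neq y\,,\qquad H_\phi(x,x):=0\,.
\]
A \emph{generalized solution} of \eqref{KS} is a narrowly continuous family $(\rho(t))_{t\ge0}$ of nonnegative measures of mass $M$, with $\rho(0)=\rho_0$, such that
\begin{equation}\label{Weak}
\frac d{dt}\int\phi\,d\rho=\cA_t[\phi]:=\int\Delta\phi\,d\rho-\frac1{4\pi}\iint H_\phi\,d\rho\,d\rho-\frac1{4\pi}\int D^2\phi:d\nu
\end{equation}
in the sense of distributions in time, for all $\phi\in C_c^\infty(\R^2)$. The \emph{defect measure} $\nu(t)$ depends measurably on $t$, takes values in the nonnegative symmetric matrices, and satisfies
\begin{equation}\label{Defect}
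\tr\nu(t)\le\sum_{x\in\R^2}\rho(t,\{x\})^2\,\delta_x\quad\mbox{for a.e. }t>0\,.
\end{equation}
Global generalized solutions are obtained by regularizing the kernel, and the initial measure if needed, and passing to the limit along a subsequence \cite{P,DS}.

What is known of their large time behavior is formal. Assuming that $\rho$ is made of a smooth density and of smoothly moving atoms, Dolbeault and Schmeiser derived equations for these components \cite{DS}. The second moment then decreases, which suggests convergence to a single Dirac mass. P.-H.~Chavanis and R.~Mannella \cite[Section~5]{CM} predicted that the mass of the aggregate tends to $M$ algebraically, by neglecting the self-attraction of the cells around it. On the rigorous side, S.~Luckhaus, Y.~Sugiyama and J.J.L.~Vel\'azquez \cite{LSV} described the structure of the limits of two regularizations in bounded domains, and G.~Fl\"uchter \cite{F} proved that the whole mass is absorbed for a class of radial solutions in dimension three or more.

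From now on $M>8\pi$. We set
\[
\gamma:=\frac M{4\pi}>2\,,\qquad\lambda:=\sqrt{\gamma^2+1}-\gamma\,,
\]
and we denote the heat kernel and the normalized incomplete Gamma function by
\[
G_t(x):=\frac{e^{-|x|^2/4t}}{4\pi t}\quad\mbox{and}\quad Q(z):=\frac1{\Gamma(\gamma)}\int_0^zs^{\gamma-1}e^{-s}\,ds\,.
\]

\begin{Teo}\label{Thm:Main}
Let $\rho$ be any generalized solution of \eqref{KS} with mass $M>8\pi$. There is a time $T\ge0$ such that
\[
\rho(t)=a(t)\,\delta_{X(t)}+u(t,x-X(t))\,dx\quad\forall\;t>T\,,
\]
where $u(t)\in L^1_+(\R^2)$, $X$ is locally Lipschitz, and $a$ is nondecreasing and converges to $M$. Assume moreover that $\rho_0$ is not a finite sum of atoms all of mass at least $8\pi$.
\begin{enumerate}
\item[{\rm(i)}] If $\int|x|^{2\gamma}d\rho_0<\infty$, there is a constant $A>0$ such that
\[
\lim_{t\to\infty}\big\|\,t^\gamma\,u(t)-A\,G_t\,\big\|_{L^1(\R^2)}=0\,.
\]
In particular $M-a(t)\sim A\,t^{-M/4\pi}$. The point $X(t)$ converges to the center of mass of $\rho_0$.
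\item[{\rm(ii)}] If $\int|x|^{2\gamma+\lambda}d\rho_0<\infty$, then
\[
\big\|\,t^\gamma\,u(t)-A\,G_t\,\big\|_{L^1(\R^2)}=O\big(t^{-\lambda/2}\big)\quad\mbox{as}\quad t\to\infty\,.
\]
The exponent $\lambda/2$ is optimal for every $M>8\pi$.
\item[{\rm(iii)}] If $\int|x|^{2\gamma}d\rho_0=\infty$, then
\[
M-a(t)\sim\int Q\Big(\frac{|x|^2}{4t}\Big)\,d\rho_0(x)\quad\mbox{as}\quad t\to\infty\,.
\]
\end{enumerate}
\end{Teo}

For the purely atomic data which have been set aside, (i) and the bound in (ii) hold with $A\ge0$. For all other data, the collapse is total but is never completed in finite time. As an example of (iii), a tail $\rho_0(x)\sim|x|^{-2-2q}$ leaves a halo with mass of order $t^{-q}$ if $0<q<\gamma$, and of order $t^{-\gamma}\log t$ if $q=\gamma$.

Theorem~\ref{Thm:Main} is the supercritical counterpart of the main result of \cite{CD}. The length scale $\sqrt t$ is the same, but the amplitude now has an anomalous exponent, and the spectral gap $\lambda$ depends on the mass. The main difficulty is to reach the asymptotic regime. A solution may blow up several times and its atoms may collide. The free energy, on which the subcritical theory is built, is not defined once an atom is present, and \eqref{Weak} comes with no regularity in space. We replace the free energy by a monotone quantity which makes sense for all measures, and we derive from it the regularity that is needed.

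The plan is as follows. In Section~\ref{Sec:Gen} we identify the defect measure and prove two estimates on bounded time intervals. Section~\ref{Sec:Mono} contains the monotonicity formula (Proposition~\ref{Prop:Mono}), which produces the dominant atom and controls its motion. The linearized operator is studied in Section~\ref{Sec:Lin}. In Section~\ref{Sec:NL} we show that the halo follows the linear evolution with a small relative error, uniformly in time (Theorem~\ref{Thm:Lin}). Theorem~\ref{Thm:Main} is deduced from these results in Section~\ref{Sec:Large}.

We write $\jx=\sqrt{1+|x|^2}$, $B_r=B(0,r)$, and $\|\cdot\|$ for the total variation of a measure or the $L^1$ norm of a function. Unless otherwise stated, $c$ and $C$ are positive constants which depend only on $M$.

\section{Generalized solutions}\label{Sec:Gen}

We have $|\cA_t[\phi]|\le C\,\|D^2\phi\|_\infty$. By truncation and regularization, \eqref{Weak} therefore holds for all $\phi\in C_b^2(\R^2)$. It also holds, with the additional term $\int\partial_t\phi\,d\rho$, for time-dependent functions such that $\phi$, $\partial_t\phi$, $\nabla\phi$ and $D^2\phi$ are bounded and continuous. Since $C_0^2(\R^2)$ is separable, there is a set of times of full measure at which \eqref{Weak} holds pointwise, for all $\phi\in C^2_0(\R^2)$ at once.

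The kernel $H_\phi$ will be estimated as follows. Let $\ell\ge0$ be any function such that $\nabla\phi=0$ wherever $\ell=0$. Then
\begin{equation}\label{Pair}
|H_\phi(x,y)|\le w(x)+w(y)\quad\mbox{with}\quad w(x):=\sup_{|z-x|\le\ell(x)/2}|D^2\phi(z)|+\frac{2\,|\nabla\phi(x)|}{\ell(x)}\,,
\end{equation}
where we set $w=0$ on $\{\ell=0\}$. Indeed, we may assume that $\ell(y)\le\ell(x)$. If $|x-y|\le\ell(x)/2$ we use the mean value inequality, and otherwise we bound the two gradients separately.

Our first result says that atoms do not diffuse. The identity was found in \cite{DS} under smoothness assumptions. We obtain it for all generalized solutions with a two-particle test function, a device used for other purposes in \cite{FT}.

\begin{Lemma}\label{Lem:Atoms}
For a.e.~$t>0$, all atoms of $\rho(t)$ have mass at least $8\pi$, and
\begin{equation}\label{Closed}
\cA_t[\phi]=\int\Delta\phi\,d\rho^d-\frac1{4\pi}\iint H_\phi\,d\rho\,d\rho\,,
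\end{equation}
where $\rho^d(t)$ is the non-atomic part of $\rho(t)$.
\end{Lemma}

\begin{proof}
For $\Phi\in C_c^\infty(\R^2\times\R^2)$ we have
\begin{equation}\label{Product}
\frac d{dt}\iint\Phi\,d\rho\,d\rho=\cA_t\Big[\int\Phi(\cdot,y)\,d\rho(t,y)\Big]+\cA_t\Big[\int\Phi(x,\cdot)\,d\rho(t,x)\Big]\,.
\end{equation}
This is clear for sums of tensor products, and these are dense in the $C^2$ norm. Take $k,\chi\in C_c^\infty(\R^2)$, set $S=D^2k(0)$, and choose $\Phi(x,y)=\eps^2\,k((x-y)/\eps)\,\chi(y)$. Let $\phi_\eps$ be either of the two functions to which $\cA_t$ is applied in \eqref{Product}. As $\eps\to0$, both $\Phi$ and $\nabla\phi_\eps$ tend to $0$ uniformly, while $D^2\phi_\eps$ is bounded and converges pointwise to $\chi(x)\,\rho(t,\{x\})\,S$. In particular $H_{\phi_\eps}$ is bounded and tends to $0$ pointwise.

Let $x_i$ be the atoms of $\rho(t)$, let $a_i$ be their masses, and write $\nu(t)=\sum_i\nu_i\,\delta_{x_i}$, which is possible by \eqref{Defect}. We integrate \eqref{Product} over an arbitrary time interval and pass to the limit by dominated convergence. This gives
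\[
\sum_i\chi(x_i)\,a_i\,S:\Big(a_i\,\mathrm{Id}-\frac{\nu_i}{4\pi}\Big)=0\quad\mbox{for a.e. }t\,.
\]
Letting $\chi$ and $S$ run through countable dense sets, we find that $\nu_i=4\pi a_i\,\mathrm{Id}$ for all $i$ and a.e.~$t$. This is \eqref{Closed}, and \eqref{Defect} now reads $8\pi a_i\le a_i^2$.
\end{proof}

The next lemma controls the tails on bounded time intervals.

\begin{Lemma}\label{Lem:Tails}
Let $W\in C_b^2(\R^2)$ be positive, with $|D^jW|\le C_0\,\jx^{-j}\,W$ for $j=1,2$. Then
\[
\Big|\frac d{dt}\int W\,d\rho\,\Big|\le C(M,C_0)\int\jx^{-2}\,W\,d\rho\,.
\]
If $\int|x|^p\,d\rho_0$ is finite for some $p>0$, then $\int|x|^p\,d\rho(t)$ is locally bounded in $t$.
\end{Lemma}

\begin{proof}
On the ball $B(x,\jx/2)$ we have $W\le e^{C_0}\,W(x)$, so the first claim follows from \eqref{Closed} and \eqref{Pair} with $\ell=\jx$. For the second one, apply Gronwall's lemma with $W=(\jx^{-2}+R^{-2})^{-p/2}$ and let $R\to\infty$.
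\end{proof}

The following minimum principle will show that $A$ is positive.

\begin{Lemma}\label{Lem:Positive}
If $\rho_0$ is not a finite sum of atoms all of mass at least $8\pi$, then $\rho(t)$ has unbounded support for every $t>0$.
\end{Lemma}

\begin{proof}
Fix $t_1>0$. Sums of atoms of mass at least $8\pi$ with total mass $M$ form a narrowly closed set. By Lemma~\ref{Lem:Atoms}, there is therefore $t_0\in(0,t_1)$ such that $\rho^d(t_0)\neq0$.

Let $\eta\in(0,1)$ be a small constant, and let $Z$ be the finite set of atoms of $\rho(t_0)$ with mass at least $\eta$. Choose $z_0\notin Z$ in the support of $\rho^d(t_0)$. By tightness, any point $z_1$ far enough from the origin satisfies $\rho(t,B(z_1,2))<\eta$ for $t\in[t_0,t_1]$. Join $z_0$ to $z_1$ by a smooth path which avoids $Z$. By compactness and narrow continuity, there are $r\in(0,1)$ and $\delta\in(0,t_1-t_0)$ such that $\rho(t,B(z,2r))\le\eta$ for all $z$ on the path and all $t\in[t_0,t_0+\delta]$. Let $z(t)$ be a $C^1$ curve which runs along the path during this interval and then stays at $z_1$. Thus $\rho(t,B(z(t),2r))\le\eta$ on $[t_0,t_1]$, and this ball contains no atom for a.e.~$t$.

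We test the equation with $\phi=\psi^4$, where $\psi=(1-|x-z(t)|^2/r^2)_+$. Then $\Delta\phi=r^{-2}(48\,\psi^2-64\,\psi^3)$. By \eqref{Pair} with $\ell=r\psi$, pairs of points of $B(z(t),2r)$ contribute at most $C\eta\,r^{-2}\int\psi^2d\rho$ to the double integral. The other pairs and the term $\partial_t\phi$ contribute at most a multiple of $\int\psi^3d\rho$. If $\eta$ is small enough, we get
\[
\frac d{dt}\int\psi^4\,d\rho\ge\int\big(24\,r^{-2}\,\psi^2-C_1\,\psi^3\big)\,d\rho\ge-\,C_2\int\psi^4\,d\rho\,,
\]
with constants that depend on $r$ and on the curve. The integral of $\psi^4$ is positive at time $t_0$, hence also at time $t_1$. So $\rho(t_1,B(z_1,1))>0$.
\end{proof}

\section{A monotonicity formula}\label{Sec:Mono}

Let $a(t):=\max_x\rho(t,\{x\})$ be the mass of the largest atom, and let $\mu(t):=M-a(t)$. For $\theta>0$ we define
\[
\cM_\theta[\rho]:=\max_{z\in\R^2}\int e^{-|x-z|^2/2\theta}\,d\rho(x)\,.
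\]
This quantity is nondecreasing in $\theta$. It tends to $M$ as $\theta\to\infty$, and to the mass of the largest atom as $\theta\to0$. Backward Gaussians and the optimization of their center are borrowed from mean curvature flow \cite{H,CoM}, and a monotonicity formula for classical solutions of \eqref{KS} was used by D.~Wei \cite{Wei}. Here the optimization cancels the errors due to the motion of the atom.

\subsection{Formation of the dominant atom}

This is the first of our two main estimates.

\begin{Prop}\label{Prop:Mono}
There is $\eps_0=\eps_0(M)\in(0,1)$ such that, if $0\le s<t$ and $\cM_{t-s}[\rho(s)]>M-\eps_0$, then $\sigma\mapsto\cM_{t-\sigma}[\rho(\sigma)]$ is nondecreasing on $[s,t)$ and
\[
a(t)\ge\cM_{t-s}[\rho(s)]\,.
\]
\end{Prop}

\begin{proof}
The function $F(\sigma):=\cM_{t-\sigma}[\rho(\sigma)]$ is locally Lipschitz on $[s,t)$. We claim that $F'\ge0$ a.e.~on the set $\{F>M-\eps_0\}$. Consider a time $\sigma$ in this set at which $F$ is differentiable, \eqref{Weak} holds pointwise, and Lemma~\ref{Lem:Atoms} applies. Then $F'(\sigma)$ can be computed with a maximizer $z$ kept fixed. After a translation and a parabolic dilation, $z=0$ and $t-\sigma=1$. With $g(x)=e^{-|x|^2/2}$ and $h=-H_g$, we have
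\begin{equation}\label{Optimal}
\int(1-g)\,d\rho<\eps_0\,,\qquad\int x\,g\,d\rho=0\,,
\end{equation}
and \eqref{Closed} gives
\[
F'=-\frac12\int|x|^2g\,d\rho+\int(|x|^2-2)\,g\,d\rho^d+\frac1{4\pi}\iint h\,d\rho\,d\rho\,.
\]
For $x\neq y$,
\[
h(x,y)=g(x)+\big(g(x)-g(y)\big)\,\frac{y\cdot(x-y)}{|x-y|^2}\,.
\]
This identity, the boundedness of $h$, and \eqref{Pair} with $\ell=1/\jx$ show that
\begin{equation}\label{hBounds}
|h(x,y)-g(x)|\le C\min\{1,|y|\}\,,\qquad|h(x,y)|\le C\big(\jx^2g(x)+\langle y\rangle^2g(y)\big)\,.
\end{equation}
We distinguish two cases, according to the size of $\mu=\mu(\sigma)$ relative to a constant $\eps_1\in(0,1)$.

\medskip\noindent\emph{Case 1: $\mu<\eps_1$.} By Lemma~\ref{Lem:Atoms}, $\rho=a\,\delta_X+\rho^d$ with $a\ge8\pi$, and $\rho^d$ has mass $\mu$. Let $J:=\int\jx^2g\,d\rho^d$, so that $J\le C\mu$. The inequality in \eqref{Optimal} gives $g(X)\ge1/2$. The identity in \eqref{Optimal} reads $a\,X\,g(X)=-\int x\,g\,d\rho^d$, so $|X|\le CJ$. By \eqref{hBounds},
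\[
F'\ge\int\Big(\frac{|x|^2}2-2+\frac a{2\pi}\Big)\,g\,d\rho^d-C\,|X|^2-C\mu\,|X|-C\mu\,J\ge\Big(\frac12-C\eps_1\Big)J\,.
\]
We fix $\eps_1$ so that the right-hand side is nonnegative.

\medskip\noindent\emph{Case 2: $\mu\ge\eps_1$.} If $a_i$ are the masses of the atoms, the complement of the diagonal has $\rho\otimes\rho$ measure $M^2-\sum_ia_i^2\ge M\mu$. By \eqref{Optimal} and \eqref{hBounds}, the integral of $|h-1|$ over this set is at most $C\sqrt{\eps_0}$. Moreover $\frac12|x|^2g\le1-g$, and $\rho^d$ has mass at most $\mu$. Hence
\[
F'\ge-\,2\mu+\frac{M\mu}{4\pi}-C\sqrt{\eps_0}\ge(\gamma-2)\,\eps_1-C\sqrt{\eps_0}\,,
\]
which is nonnegative if $\eps_0$ is small enough.

\medskip This proves the claim, so $F$ is nondecreasing. For any $\theta>0$ we have $F(\sigma)\le\cM_\theta[\rho(\sigma)]$ when $\sigma$ is close to $t$. Hence $F(s)\le\cM_\theta[\rho(t)]$, and it remains to let $\theta\to0$.
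\end{proof}

Taking $s=0$ and $z=0$, we obtain total collapse for any initial measure.

\begin{Corollary}\label{Cor:Collapse}
We have $\mu(t)\le\int\big(1-e^{-|x|^2/2t}\big)\,d\rho_0$ as soon as the right-hand side is less than $\eps_0$. In particular $\lim_{t\to\infty}a(t)=M$.
\end{Corollary}

\subsection{The frame of the atom}

Let $T$ be a time such that $\mu(T)<\eps_0$. By Proposition~\ref{Prop:Mono}, $\mu$ is nonincreasing on $[T,\infty)$. The largest atom carries more than half of the mass, so its position $X(t)$ is unique, and it is continuous because $\rho$ is narrowly continuous. Let $u(t)$ be the translate of $\rho(t)-a(t)\,\delta_{X(t)}$ by $-X(t)$. At this stage $u(t)$ is only a measure of mass $\mu(t)$ with $u(t,\{0\})=0$, which is non-atomic for a.e.~$t$.

Proposition~\ref{Prop:Mono} with $z=X(s)$ shows that
\begin{equation}\label{MassDecay}
\mu(t)\le\int\Big(1-e^{-|x|^2/2(t-s)}\Big)\,du(s)\quad\forall\;t>s\ge T\,.
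\end{equation}
For $t=s+r^2$, this implies
\begin{equation}\label{Ball}
u(s,B_r)\le2\,\big(\mu(s)-\mu(s+r^2)\big)\,.
\end{equation}
Hence $\int_s^{s+\theta}u(t,B_r)\,dt\le2\,\mu(s)\min\{r^2,\theta\}$. Integrating against $r^{-2}\,dr$, we find
\begin{equation}\label{Beta}
\int_s^{s+\theta}\beta(t)\,dt\le4\,\mu(s)\sqrt\theta\quad\mbox{where}\quad\beta(t):=\int\frac{du(t)}{|x|}\,.
\end{equation}

\begin{Lemma}\label{Lem:Motion}
If $\mu(T)$ is small enough, depending only on $M$, then $X$ is locally absolutely continuous on $[T,\infty)$ and $|\dot X|\le C\beta$ a.e.
\end{Lemma}

\begin{proof}
Let $\zeta$ be a smooth vector field supported in $B_2$, with $\zeta(x)=x$ for $|x|\le1$. Given $s\ge T$ and $r>0$, we test the equation with the components of $\phi(x)=r\,\zeta((x-X(s))/r)$. As long as $|X(t)-X(s)|\le r$, the support of $\phi$ lies in $B(X(t),3r)$. Since $|H_\phi|\le C\min\{1/r,1/|x-y|\}$, we deduce that
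\[
|\Delta\phi(x)|\le\frac C{|x-X(t)|}\quad\mbox{and}\quad|H_\phi(x,y)|\le\frac C{\max\{|x-X(t)|,|y-X(t)|\}}\,.
\]
By \eqref{Closed}, $|\cA_t[\phi]|\le C\beta(t)$. The atom contributes $a(t)\,(X(t)-X(s))$ to $\int\phi\,d\rho(t)$, and so
\begin{equation}\label{Step}
|X(t)-X(s)|\le C\int_s^t\beta+C\,r\,\big(u(s,B_{3r})+u(t,B_{3r})\big)\,.
\end{equation}
If $t\le s+r^2$, the right-hand side is at most $C\mu(T)\,r\le r/2$ by \eqref{Beta}. By continuity of $X$, \eqref{Step} therefore holds on the whole interval $[s,s+r^2]$.

Now divide an arbitrary interval $[s,t]$ into equal steps $t_k=s+k\,r^2$ and add the corresponding inequalities. By \eqref{Ball},
\[
\sum_ku(t_k,B_{3r})\le2\sum_k\big(\mu(t_k)-\mu(t_{k+9})\big)\le18\,\mu(T)\,.
\]
Letting $r\to0$, we get $|X(t)-X(s)|\le C\int_s^t\beta$.
\end{proof}

Approximating $X$ in $W^{1,1}_{\rm loc}$ by smooth curves, we can now use test functions of the form $\phi(t,x-X(t))$. Assume that $\phi(t,0)=0$ and $\nabla\phi(t,0)=0$. Then $H_\phi(x,0)=x\cdot\nabla\phi/|x|^2$, and since $a=M-\mu$, equation \eqref{Closed} becomes
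\begin{equation}\label{Frame}
\frac d{dt}\int\phi\,du=\int(\partial_t\phi+\LL\phi)\,du+\cR_t[\phi]\,,
\end{equation}
where
\[
\LL\phi:=\Delta\phi-2\gamma\,\frac{x\cdot\nabla\phi}{|x|^2}\quad\mbox{and}\quad\cR_t[\phi]:=\int\Big(\frac\mu{2\pi}\,\frac x{|x|^2}-\dot X\Big)\cdot\nabla\phi\,du-\frac1{4\pi}\iint H_\phi\,du\,du\,.
\]

\section{The linearized operator}\label{Sec:Lin}

The identity $|x|^{-\gamma}\,\LL\,|x|^\gamma=\Delta-\gamma^2/|x|^2$ relates $\LL$ to a Schr\"odinger operator with an inverse square potential. The heat kernel of the latter is classical. By Weber's formula \cite[\S13.31]{Wa} in each angular sector, it is
\begin{equation}\label{Kernel}
q_t(x,y)=\frac{e^{-(|x|^2+|y|^2)/4t}}{4\pi t}\sum_{k\in\mathbb Z}I_{\gamma_k}(2\xi)\,e^{ik\alpha}\,,\qquad I_\kappa(2\xi)=\sum_{j\ge0}\frac{\xi^{\kappa+2j}}{j!\,\Gamma(\kappa+j+1)}\,,
\end{equation}
where $\gamma_k=\sqrt{\gamma^2+k^2}$, $\xi=|x|\,|y|/4t$, and $\alpha$ is the angle between $x$ and $y$. As the potential is nonnegative, $0\le q_t(x,y)\le G_t(x-y)$. For $y\neq0$, the function
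\[
p_t(x,y):=\big(|x|/|y|\big)^\gamma\,q_t(x,y)
\]
solves $\partial_tp=\LL p$ in the variable $x$. We define
\[
P_t\psi(x):=\int p_t(x,y)\,\psi(y)\,dy\quad\mbox{and}\quad P_t^*u(y):=\int p_t(x,y)\,du(x)\,,
\]
with $P_0^*u=u$, and we set
\[
\omega_t(x):=\min\{1,|x|^2/t\}\,,\qquad c_\gamma:=\frac1{4^\gamma\,\Gamma(\gamma+1)}\,.
\]

\begin{Lemma}\label{Lem:Kernel}
For all $t>0$ and $j=0,1,2$, we have
\begin{gather}
|D_x^jp_t(x,y)|\le C\,t^{-1-j/2}\,\omega_t(x)^{\gamma-j/2}\,e^{-|x-y|^2/Ct}\,,\label{K1}\\
c\,\omega_t(x)^\gamma\le\int p_t(x,y)\,dy=Q\Big(\frac{|x|^2}{4t}\Big)\le C\,\omega_t(x)^\gamma\,,\label{K2}\\
\big\|\,t^\gamma\,p_t(x,\cdot)-c_\gamma\,|x|^{2\gamma}\,G_t\,\big\|\le C\,|x|^{2\gamma}\,\omega_t(x)^{\lambda/2}\,.\label{K3}
\end{gather}
\end{Lemma}

\begin{proof}
Since $\gamma_1=\gamma+\lambda$, the series in \eqref{Kernel} gives
\begin{equation}\label{Expansion}
p_t(x,y)=c_\gamma\,\frac{|x|^{2\gamma}}{t^\gamma}\,G_t(y)\,e^{-|x|^2/4t}\,\big(1+O(\xi^\lambda)\big)\quad\mbox{if}\quad\xi\le1\,.
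\end{equation}
For $\xi\ge1$ we use $q_t\le G_t(x-y)$. In both cases,
\[
p_t(x,y)\le C\min\big\{|x|/|y|,\,|x|^2/t\big\}^\gamma\,G_t(x-y)\,.
\]
The minimum is at most $2$ if $|y|\ge|x|/2$, and at most $4\,|x-y|^2/t$ otherwise. This proves \eqref{K1} for $j=0$. The cases $j=1,2$ follow from interior parabolic estimates on $B(x,\ell/2)\times(t-\ell^2/4,t]$ with $\ell=\min\{|x|,\sqrt t\}$, because the rescaled coefficients of $\LL$ are uniformly smooth on this cylinder.

Only the mode $k=0$ contributes to the integral in \eqref{K2}. With $z=|x|^2/4t$, termwise integration gives $e^{-z}\sum_jz^{\gamma+j}/\Gamma(\gamma+j+1)=Q(z)$, which is comparable to $\min\{1,z\}^\gamma$.

If $|x|^2\ge t$, then \eqref{K3} follows from \eqref{K2}. If $|x|^2\le t$, we integrate \eqref{Expansion} over $\{|y|\le4t/|x|\}$. By \eqref{K1}, the remaining region contributes at most $C\,|x|^{2\gamma}e^{-t/C|x|^2}$.
\end{proof}

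By \eqref{K1} and \eqref{K2}, $P_t\psi\to\psi$ uniformly as $t\to0$ for any $\psi\in C_c(\R^2\setminus\{0\})$. Estimate \eqref{K1} also shows that $p_t(\cdot,y)$ is of class $C^2$ and vanishes at the origin together with its derivatives. So \eqref{Frame} applies to $\phi(\sigma)=p_{t-\sigma}(\cdot,y)$, and to $\phi(\sigma)=P_{t-\sigma}\psi$ with $\psi$ bounded. For these functions we get Duhamel's formula
\begin{equation}\label{Duhamel}
\int\phi(s)\,du(s)=\int\phi(T)\,du(T)+\int_T^s\cR_\sigma[\phi(\sigma)]\,d\sigma\,,\qquad T\le s<t\,.
\end{equation}

\begin{Rem}
In the self-similar variables of \cite{CD}, the angular mode $k$ of \eqref{Kernel} decays at the exponential rate $\gamma+\gamma_k$. The lowest rate is $2\gamma$, with a Gaussian profile. The gap $\lambda$ is realized by the modes $k=\pm1$, as in the subcritical case.
\end{Rem}

\section{Asymptotic linearity of the halo}\label{Sec:NL}

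In this section we take $T$ as the origin of time and assume that $\mu_0:=\mu(0)\le\eps_*$, where $\eps_*>0$ is small and depends only on $M$. Since $\mu$ is nonincreasing, each estimate can be restarted at any later time.

\subsection{A bound on the field of the halo}

Estimate \eqref{Beta} controls the field only at the atom and only on average in time. We first make it pointwise.

\begin{Lemma}\label{Lem:Field}
If $\eps_*$ is small enough, then
\[
\sup_{z\in\R^2}\int\frac{du(s,x)}{|x-z|}\le\frac{C\mu_0}{\sqrt s}\quad\forall\;s>0\,.
\]
\end{Lemma}

\begin{proof}
Let $N(s,\theta):=\theta\,\sup_{y\neq0}P_\theta^*u(s)(y)$. By \eqref{K1}, $N\le C\mu_0$.

\medskip\noindent\emph{Step 1. $N$ controls the local mass.} By \eqref{K1} and \eqref{K2}, there is $L=L(M)$ such that the integral of $p_\theta(x,\cdot)$ over $B(x,L\sqrt\theta)$ is at least $Q(1/4)/2$ whenever $|x|\ge\sqrt\theta$. Integrating $P_\theta^*u(s)$ over $B(z,(L+1)\sqrt\theta)$, we get
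\begin{equation}\label{Local}
u\big(s,B(z,\sqrt\theta)\setminus B_{\sqrt\theta}\big)\le C\,N(s,\theta)\quad\forall\;z\in\R^2\,.
\end{equation}
We cover $\{|x|\ge\sqrt\theta\}$ by a lattice of such balls, and we split $B_{\sqrt\theta}\setminus\{0\}$ into dyadic annuli. This gives, for all $y$,
\begin{equation}\label{Weighted}
\int\omega_\theta(x)\,e^{-|x-y|^2/C\theta}\,du(s,x)\le C\sum_{k\ge0}4^{-k}\,N(s,4^{-k}\theta)\,.
\end{equation}

\noindent\emph{Step 2. An estimate of $N$.} Fix $\delta>0$ and $t_1>0$. Let $K$ be the smallest constant such that
\[
N(s,\theta)\le K\,\Big(\frac{\delta+\theta}{s+\theta}\Big)^{3/4}\quad\forall\;s\in[0,t_1]\,,\ \theta>0\,.
\]
It is finite because $\delta>0$. Replacing $\theta$ by $4^{-k}\theta$ multiplies the right-hand side by at most $4^{3k/4}$, so the sum in \eqref{Weighted} is at most $CK\,((\delta+\theta)/(s+\theta))^{3/4}$. We now use \eqref{K1}, Lemma~\ref{Lem:Motion}, and \eqref{Pair} with $\ell=\min\{|x|,\sqrt\theta\}$. Since $\gamma-1>1$, they give
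\[
\big|\cR_s[p_\theta(\cdot,y)]\big|\le\frac{CK}\theta\,\Big(\frac{\mu_0}\theta+\frac{\beta(s)}{\sqrt\theta}\Big)\Big(\frac{\delta+\theta}{s+\theta}\Big)^{3/4}\,.
\]
Insert this bound in \eqref{Duhamel} with $t=s+\theta$. On each interval $2^k\theta\le t-\sigma\le2^{k+1}\theta$, the integral of $\mu_0/(t-\sigma)+\beta(\sigma)/\sqrt{t-\sigma}$ is at most $C\mu_0$ by \eqref{Beta}. Hence
\[
N(s,\theta)\le C\mu_0\,\frac\theta t+CK\mu_0\sum_{k\ge0}2^{-k}\Big(\frac{\delta+2^k\theta}t\Big)^{3/4}\le C\mu_0\,(1+K)\,\Big(\frac{\delta+\theta}{s+\theta}\Big)^{3/4}\,.
\]
Thus $K\le C\mu_0\,(1+K)$, and $K\le C\mu_0$ if $\eps_*$ is small. Letting $\delta\to0$ and $t_1\to\infty$, we obtain $N(s,\theta)\le C\mu_0\,(\theta/s)^{3/4}$.

\medskip\noindent\emph{Step 3. Conclusion.} We apply \eqref{Local} with $\theta=r^2$, add the dyadic annuli of $B_r$, and recall that $u(s,\{0\})=0$. This yields
\[
u(s,B(z,r))\le C\mu_0\min\big\{1,(r^2/s)^{3/4}\big\}\,.
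\]
An integration against $r^{-2}\,dr$ ends the proof.
\end{proof}

Let us restart Lemma~\ref{Lem:Field} at time $s/2$ and bound the two gradients in $H_\phi$ separately. For a.e.~$s>0$ we obtain
\begin{equation}\label{Remainder}
|\dot X(s)|+\beta(s)\le\frac{C\mu(s/2)}{\sqrt s}\quad\mbox{and}\quad|\cR_s[\phi]|\le C\mu(s/2)\int\Big(\frac1{\sqrt s}+\frac1{|x|}\Big)\,|\nabla\phi|\,du(s)\,.
\end{equation}

\subsection{Comparison with the linear evolution}

For $q>0$, consider the truncated moments
\[
\Theta_q(t):=\int\omega_t(x)^q\,du(0,x)\,.
\]
They are nonincreasing in $t$ and satisfy $\Theta_q(t/2)\le2^q\,\Theta_q(t)$. By \eqref{K2}, $\Theta_\gamma(t)$ is comparable to the mass of $P_t^*u(0)$. Our second main estimate is therefore a bound on the \emph{relative} error.

\begin{Teo}\label{Thm:Lin}
If $\eps_*$ is small enough, then $u(t)\in L^1(\R^2)$ for all $t>0$, and
\[
\big\|P_{t-s}^*u(s)-P_t^*u(0)\big\|\le C\mu_0\,\Theta_\gamma(t)\quad\mbox{whenever}\quad0<s\le t\,.
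\]
\end{Teo}

\begin{proof}
We may assume that $\mu_0>0$, since otherwise $u\equiv0$. Fix $t_1>0$ and let $K$ be the supremum of $\|P^*_{t-s}u(s)\|/\Theta_\gamma(t)$ over $0<s\le t\le t_1$. It is at most $\mu_0/\Theta_\gamma(t_1)$. By \eqref{K2},
\begin{equation}\label{Apriori}
\mu(s)\le K\,\Theta_\gamma(s)\quad\mbox{and}\quad u\big(s,\{|x|^2\ge\tau\}\big)\le CK\,\Theta_\gamma(\tau)\quad\mbox{for}\quad0<s\le\tau\le t_1\,.
\end{equation}
Let $t\le t_1$, $|\psi|\le1$ and $\phi(s)=P_{t-s}\psi$. By \eqref{K1}, $|\nabla\phi(s)|\le C\,(t-s)^{-1/2}\,\omega_{t-s}^{\gamma-1/2}$.

\medskip\noindent\emph{Step 1. The times $s\ge t/2$.} By \eqref{Remainder},
\begin{equation}\label{Late}
|\cR_s[\phi(s)]|\le\frac{C\,\mu(t/4)^2}{\sqrt{s\,(t-s)}}\,.
\end{equation}
By \eqref{Apriori}, the integral over $(t/2,t)$ is at most $CK\mu_0\,\Theta_\gamma(t)$.

\medskip\noindent\emph{Step 2. The times $s\le t/2$.} Distinguishing $|x|\le\sqrt s$ from $|x|\ge\sqrt s$, we find
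\begin{align*}
\Big(\frac1{\sqrt s}+\frac1{|x|}\Big)\,|\nabla\phi(s)|&\le\frac C{\sqrt{st}}\,\max\Big\{\frac st,\omega_t\Big\}^{\gamma-\frac12}\\
&\le\frac C{\sqrt{st}}\,\Big[\Big(\frac st\Big)^{\gamma-\frac12}+\int_s^t\Big(\frac\tau t\Big)^{\gamma-\frac12}\mathbf 1_{\{|x|^2\ge\tau\}}\,\frac{d\tau}\tau\Big]\,.
\end{align*}
We integrate against $u(s)$ and use \eqref{Apriori}. The bound obtained for the first term is comparable to the part $s\le\tau\le2s$ of the bound obtained for the second. Since $\mu(s/2)\le\Theta_1(s)$ by \eqref{MassDecay}, estimate \eqref{Remainder} gives
\[
|\cR_s[\phi(s)]|\le CK\,\frac{\Theta_1(s)}{\sqrt{st}}\int_s^t\Big(\frac\tau t\Big)^{\gamma-\frac12}\Theta_\gamma(\tau)\,\frac{d\tau}\tau\,.
\]
Direct integrations show that
\[
\int_0^\tau\omega_s\,\frac{ds}{\sqrt s}\le4\,\sqrt{\tau\,\omega_\tau}\quad\mbox{and}\quad\int_0^t\Big(\frac\tau t\Big)^\gamma\omega_\tau^{\gamma+\frac12}\,\frac{d\tau}\tau\le3\,\omega_t^\gamma\,,
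\]
while $\Theta_\gamma\,\Theta_{1/2}\le\mu_0\,\Theta_{\gamma+1/2}$ by H\"older's inequality. By Fubini's theorem,
\[
\int_0^{t/2}|\cR_s[\phi(s)]|\,ds\le CK\int_0^t\Big(\frac\tau t\Big)^\gamma\,\Theta_\gamma(\tau)\,\Theta_{1/2}(\tau)\,\frac{d\tau}\tau\le CK\mu_0\,\Theta_\gamma(t)\,.
\]

\noindent\emph{Step 3. Conclusion.} By \eqref{Duhamel},
\begin{equation}\label{WithK}
\big\|P_{t-s}^*u(s)-P_t^*u(0)\big\|\le CK\mu_0\,\Theta_\gamma(t)
\end{equation}
for $s<t\le t_1$. If $\psi\in C_c(\R^2\setminus\{0\})$, the continuity of $\rho$ and $X$ shows that $\int P_{t-s}\psi\,du(s)\to\int\psi\,du(t)$ as $s\uparrow t$. Since $u(t,\{0\})=0$, \eqref{WithK} also holds for $s=t$. It follows that $K\le C+CK\mu_0$. If $\eps_*$ is small, then $K\le C$ independently of $t_1$, and \eqref{WithK} is the announced estimate.

The same limit and \eqref{Late} give $\|u(t)-P^*_{t-s}u(s)\|\le C\sqrt{(t-s)/t}$ for $t/2\le s<t$. So $u(t)$ is a limit of integrable functions in total variation, and it belongs to $L^1(\R^2)$.
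\end{proof}

\section{The large time behavior}\label{Sec:Large}

We can now prove Theorem~\ref{Thm:Main}. By Corollary~\ref{Cor:Collapse}, there is a time $T$ such that $\mu(T)\le\eps_*$. The decomposition of $\rho(t)$ and the properties of $a$ and $X$ follow from Section~\ref{Sec:Mono}, from \eqref{Remainder} and from Theorem~\ref{Thm:Lin}. If $u(s)=0$ for some $s\ge T$, then $u$ vanishes at all later times, which is the case $A=0$. Lemma~\ref{Lem:Positive} excludes this under the assumption made on $\rho_0$. So we suppose that $u(s)\neq0$ for all $s\ge T$.

\subsection{Convergence to the Gaussian profile}

Assume that $\int|x|^{2\gamma}d\rho_0$ is finite. By Lemma~\ref{Lem:Tails},
\[
A(s):=c_\gamma\int|x|^{2\gamma}\,du(s)\in(0,\infty)\quad\forall\;s\ge T\,.
\]
By \eqref{K3} and dominated convergence, $\|t^\gamma P^*_{t-s}u(s)-A(s)\,G_t\|\to0$ as $t\to\infty$. Theorem~\ref{Thm:Lin}, started at time $s$, then gives
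\begin{equation}\label{Limsup}
\limsup_{t\to\infty}\big\|\,t^\gamma\,u(t)-A(s)\,G_t\,\big\|\le C\mu(s)\,A(s)\,.
\end{equation}
The upper and lower limits of $t^\gamma\mu(t)$ thus lie between $(1-C\mu(s))\,A(s)$ and $(1+C\mu(s))\,A(s)$. Since $\mu(s)\to0$, they are finite, positive and equal. We call $A$ their common value, so that
\begin{equation}\label{Amplitude}
|A-A(s)|\le C\mu(s)\,A(s)\,.
\end{equation}
Letting $s\to\infty$ in \eqref{Limsup} proves the convergence in (i).

Testing \eqref{Weak} with truncations of linear functions shows that the center of mass is conserved. Hence $\int x\,d\rho_0=M\,X(t)+\int x\,du(t)$, and the last integral tends to $0$ by H\"older's inequality. This completes the proof of (i).

\subsection{The optimal rate}

We take $T$ as the origin of time, which changes $t^{-\gamma}G_t$ by $O(t^{-\gamma-1})$ in $L^1$. Let $m:=\int\jx^{2\gamma}du(0)$. Theorem~\ref{Thm:Lin}, used once with $t=s$ and once with $t\to\infty$, shows that
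\begin{equation}\label{Moments}
\mu(s)\le C\,m\,(1+s)^{-\gamma}\quad\mbox{and}\quad A(s)\le C\,m\,.
\end{equation}
Fix $t\ge1$ and $|\psi|\le1$, and consider
\[
\phi(s,x):=t^\gamma\,P_{t-s}\psi(x)-c_\gamma\,|x|^{2\gamma}\int\psi\,G_t\,dy\,.
\]
Since $\LL|x|^{2\gamma}=0$, this function solves $\partial_s\phi+\LL\phi=0$. For $s\le3t/4$ we have $\|(1-s/t)^{-\gamma}G_{t-s}-G_t\|\le Cs/t$, and so \eqref{K3} yields
\begin{equation}\label{PhiBound}
|\phi(s,x)|\le C\,t^{-\lambda/2}\,|x|^{2\gamma}\,(|x|^2+s)^{\lambda/2}\,.
\end{equation}
For $s\le t/2$ it follows that
\[
|\nabla\phi(s,x)|\le C\,t^{-\lambda/2}\,|x|^{2\gamma-1}\,(|x|^2+s)^{\lambda/2}\,.
\]
Here we use interior estimates on $B(x,|x|/2)\times[s,s+|x|^2/4)$ if $|x|^2\le t$, and \eqref{K1} otherwise.

Although $\phi$ is unbounded, it can be used in \eqref{Frame} after a truncation, because of \eqref{Remainder} and \eqref{Moments}. Since $\lambda<1$, these two estimates also give
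\[
\int_0^{t/2}|\cR_s[\phi(s)]|\,ds\le C\,t^{-\lambda/2}\int_0^\infty\frac{\mu(s/2)}{\sqrt s}\int(1+s+|x|^2)^\gamma\,du(s)\,ds\le C\,m^2\,t^{-\lambda/2}\,.
\]
At the final time $s=t/2$, we have
\[
\int\phi(t/2)\,du(t/2)=\int\psi\,\big(t^\gamma\,P^*_{t/2}u(t/2)-A(t/2)\,G_t\big)\,dy\,.
\]
Theorem~\ref{Thm:Lin}, started at $t/2$, gives $\|u(t)-P^*_{t/2}u(t/2)\|\le C\mu(t/2)^2\le Cm^2t^{-2\gamma}$, and \eqref{Amplitude} gives $|A-A(t/2)|\le Cm^2t^{-\gamma}$. Altogether,
\begin{equation}\label{Sharp}
\Big|\int\psi\,\big(t^\gamma\,u(t)-A\,G_t\big)\,dy-\int\phi(0)\,du(0)\Big|\le C\,m^2\,t^{-\lambda/2}\,.
\end{equation}
Under the assumption of (ii), $\int|x|^{2\gamma+\lambda}du(0)$ is finite by Lemma~\ref{Lem:Tails}. The rate follows from \eqref{PhiBound} and \eqref{Sharp}, by taking the supremum over $\psi$.

To see that it is optimal, consider a generalized solution with initial datum $(M-\eps)\,\delta_0+\eps\,\delta_e$, where $e=(1,0)$ and $0<\eps\le\eps_*$. Then $T=0$ is admissible and $m=2^\gamma\eps$. For $\psi(y)=y_1/|y|$ we have $\int\psi\,G_t\,dy=0$, and only the modes $k=\pm1$ of \eqref{Kernel} contribute to $P_t\psi$. Keeping the first term of the series of $I_{\gamma_1}$, we get
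\[
\phi(0,e)=\frac{t^\gamma\,e^{-1/4t}}{2t}\int_0^\infty r^{1-\gamma}\,e^{-r^2/4t}\,I_{\gamma_1}\Big(\frac r{2t}\Big)\,dr\ge c\,t^{-\lambda/2}\quad\forall\;t\ge1\,.
\]
By \eqref{Sharp}, $\|t^\gamma u(t)-A\,G_t\|\ge(c\,\eps-C\eps^2)\,t^{-\lambda/2}$, and the coefficient is positive if $\eps$ is small. This completes the proof of (ii).

\subsection{Heavy tails}

We return to the original time variable and assume that $\int|x|^{2\gamma}d\rho_0=\infty$. Let $\Sigma(t):=\int Q(|x|^2/4t)\,d\rho_0$. By Fatou's lemma, $t^{-\gamma}=o(\Sigma(t))$. For fixed $s\ge T$, Theorem~\ref{Thm:Lin} and \eqref{K2} show that
\[
|\mu(t)-\Sigma_s(t)|\le C\mu(s)\,\Sigma_s(t)\quad\mbox{with}\quad\Sigma_s(t):=\int Q\Big(\frac{|x-X(s)|^2}{4\,(t-s)}\Big)\,d\rho(s)\,.
\]
Since $\mu(s)$ is arbitrarily small, it is enough to prove that $\Sigma_s(t)\sim\Sigma(t)$ as $t\to\infty$.

Let $W_t(x):=Q(\jx^2/4t)$. Because $0\le zQ'(z)\le\gamma\,Q(z)$, the ratios of the integrands of $\Sigma$ and $\Sigma_s$ to $W_t$ tend to $1$ as $|x|$ and $t$ tend to infinity. On bounded sets, all three functions are $O(t^{-\gamma})$. We are thus reduced to proving that $\int W_t\,d\rho(s)\sim\int W_t\,d\rho_0$.

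As $z^2|Q''(z)|\le C\,Q(z)$, Lemma~\ref{Lem:Tails} applies to $W_t$ with a constant independent of $t$. Gronwall's lemma and a splitting at $|x|=R\ge1$ give
\[
\Big|\int W_t\,d\rho(s)-\int W_t\,d\rho_0\Big|\le C(M,s)\,\Big(R^{-2}\int W_t\,d\rho_0+R^{2\gamma}\,t^{-\gamma}\Big)\,.
\]
We divide by $\int W_t\,d\rho_0$, let $t\to\infty$, and then let $R\to\infty$. This proves (iii) and ends the proof of Theorem~\ref{Thm:Main}.\qed

\section{Concluding remarks}

We close with some comments on the method and on its limits.
\begin{enumerate}
\item Proposition~\ref{Prop:Mono} is insensitive to the number and to the nature of the singularities that the solution goes through. This is why no description of blow-up, and no uniqueness result, is needed.
\item The same formula provides regularity. Mass close to the atom has to be absorbed quickly, by \eqref{Ball}, and only a finite amount is available. This gives the velocity of the atom and allows us to linearize in its frame.
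\item In the subcritical range, the gap found in \cite{CD} comes from the invariance under translations and so does not depend on the mass. Here a translation moves the atom as well. The slowest correction is instead an asymmetry of the halo around the atom, with a gap $\lambda<\sqrt5-2$ which behaves like $2\pi/M$ for large masses.
\item The amplitude $A$ is the limit of the moment $A(s)$, which is conserved by the linear flow. It depends on the evolution before the time $T$, and we have no formula for it in terms of $\rho_0$.
\item The continuation after blow-up depends on the regularization \cite{DS,LSV}. Our results concern the class \eqref{Weak}--\eqref{Defect}. They do not cover the limits of models with a saturated sensitivity \cite{V}, in which atoms obey a different law, nor the fully parabolic system.
\end{enumerate}

\end{document}
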